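# Convex Spikes Deconvolution at the Rayleigh Limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article shows that a convex program resolves point sources down to the Rayleigh distance, in every dimension, for any number of sources and arbitrary complex amplitudes. For frequencies $|k|<f$, this distance is $1/f$ on the circle, where no method can do better, and $1.22/f$ in the plane. The program keeps the least-squares fidelity and replaces the total variation by a penalty on fractional sphere packings, which vanishes on separated measures. Above the Rayleigh distance, and for noise below a fixed fraction of the weakest spike, its solution has exactly the right number of spikes and is the global least-squares fit among separated measures. No source condition is assumed. On thin grids it recovers the exact support, whereas the Lasso and the Continuous Basis-Pursuit double the spikes. As an application, mixtures of Airy disks can be learned in polynomial time at any separation above $1.22$ times the Abbe limit. The previous constant was $1.53$, and $1.15$ is necessary. Finally, in dimension $d\ge2$, iterating the program gives stable recovery slightly below the Rayleigh distance, which is therefore not the true diffraction limit.

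## 1 Introduction

A sum of Dirac masses $m_0=\sum_{\nu=1}^Na_\nu\delta_{x_\nu}$ on the torus $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, with nonzero complex amplitudes, is observed through
$$y=\Phi m_0+w,\qquad \Phi m=\int\varphi(x)\,dm(x).\tag{1}$$
Here $\varphi$ is a $C^2$ map from $\mathbb T^d$ to a complex Hilbert space $\mathcal H$, and $w\in\mathcal H$ is noise. We call $m_0$ *$\Delta$-separated* if its points are at mutual distance at least $\Delta$. We fix $\Delta\in(0,1/2]$ and assume that $\Phi$ transmits the frequencies below a cutoff $f$:
$$\|\Phi m\|^2\ge\Delta^d\sum_{k\in\mathbb Z^d,\ |k|<f}|\hat m(k)|^2\quad\text{for every measure }m.\tag{2}$$
The factor $\Delta^d$ is a normalization. After rescaling, (2) holds for every convolution whose symbol does not vanish for $|k|<f$. Equality corresponds to the ideal low-pass filter.

Optics predicts that the sources can be resolved when their separation exceeds the *Rayleigh distance*
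$$\frac{\gamma_d}{f},\qquad \gamma_d=\frac{j}{\pi},\qquad \gamma_1=1,\quad\gamma_2=1.2196\ldots,\tag{3}$$
where $j$ is the first positive zero of the Bessel function $J_{d/2}$. We prove that convex optimization reaches this distance.

### 1.1 Sparse Regularization

The usual convex approach is the Beurling Lasso
$$\min_m\ \tfrac12\|y-\Phi m\|^2+\lambda|m|(\mathbb T^d),\tag{4}$$
which becomes the Lasso when $m$ is restricted to a grid. Its theory has three gaps. The known recovery guarantees require a separation larger than (3). Recovering the number of spikes requires in addition a non-degenerate source condition [9]. And on a thin grid this number is wrong even when that condition holds: Duval and Peyré [10] proved that, generically, at low noise the Lasso returns two spikes for each true one. They found the same behavior for the Continuous Basis-Pursuit (C-BP) of [11].

### 1.2 The Packing Relaxation

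Let $r=\Delta/2$, and let $B=B(0,r)$ be the open ball. A *fractional packing* is a nonnegative measure $\omega$ such that
$$\omega(B(z,r))\le1\quad\text{for all }z\in\mathbb T^d.\tag{5}$$
A *feasible pair* $p=(m,\omega)$ consists of a fractional packing and a measure $m=b\,\omega$ with $b\in L^2(\omega)$. A $\Delta$-separated measure defines a feasible pair, with $\omega$ the counting measure of its support. We identify the measure with that pair.

Let $\Omega(x)$ be the mean of $e^{ijx\cdot e}$ over unit vectors $e\in\mathbb R^d$, and let $\Omega_1$ be its value on $|x|=1$. For a margin $\varepsilon\in[0,1]$, define on $\mathbb T^d$
$$\theta(x)=\Big(1-\frac{\Omega(x/r)}{\Omega_1}\Big)1_B(x),\qquad\chi=\frac{1_B*\theta}{|B|},\qquad\vartheta=\frac{\theta*\theta}{|B|},\qquad\psi=\frac{\chi+\varepsilon\vartheta}2.\tag{6}$$
For $d=1$, $\theta(x)=1+\cos(\pi x/r)$ on $B$. Put
$$\Psi(m)=\iint\psi(x-x')\,dm(x)\,d\bar m(x'),\qquad R(p)=\psi(0)\int|b|^2d\omega-\Psi(m).$$
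The *packing relaxation* is
$$\min_{p\text{ feasible}}\ \mathcal J_\lambda(p)=\|y-\Phi m\|^2+R(p)+\lambda\,\omega(\mathbb T^d).\tag{$\mathcal P_\lambda$}$$
Since $\psi(x)=0$ for $|x|\ge\Delta$, the penalty $R$ vanishes on $\Delta$-separated measures. For those,
$$\mathcal J_\lambda(m)=\|y-\Phi m\|^2+\lambda\,\#\operatorname{supp}m.\tag{7}$$
Thus $\mathcal J_\lambda$ extends the $\ell^0$-penalized least-squares functional. We shall see that this extension is convex once $\Delta f\ge(1+\varepsilon)\gamma_d$.

### 1.3 Previous Works

For $d=1$ and frequencies $|k|\le f_c$, Candès and Fernandez-Granda [1] proved exact recovery by total variation minimization at separation $2/f_c$. This was lowered to $1.26/f_c$ in [13], and $1/f_c$ is asymptotically necessary [14]. For $d=2$, [1] requires $2.38/f_c$ in the maximum norm, with a square of frequencies. Exact support recovery under noise is analyzed in [9], and Li and Tang [25] obtain it for a weighted version of (4) at separation about $2.5/f_c$. Poon and Peyré [29] propose a grid-based alternative to C-BP, whose support is stable under an irrepresentability condition.

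Subspace methods reach the threshold $1/f_c$ asymptotically on the circle [27]. In the plane, Chen and Moitra [2] gave a polynomial-time algorithm for mixtures of Airy disks at separation $1.53/f$. They showed that exponentially many photons are needed below $\sqrt{4/3}/f\approx1.155/f$. The Rayleigh distance lies inside this gap. The recent multivariate method of [12] assumes a sufficiently large multiple of $1/f$.

The kernel $\psi$ is not new. Kernels of this type appear in multivariate Ingham inequalities [23] and in bounds for sphere packings [3]. They have been used to prove Lipschitz estimates and Cramér–Rao bounds for super-resolution [7, 15, 21]. In particular, Hockmann [20] deduced from essentially the same $\psi$ that the problem is well conditioned above the distance (3). These results do not provide an algorithm.

The other ingredients also have precedents. The term $\int|b|^2d\omega$ is the perspective relaxation of mixed-integer programming [16], applied to sparse regression in [8, 28]. Convexifying with a quadratic form that vanishes on the discrete feasible set goes back to [18]. Constraints like (5) model one-dimensional spike trains in [19]. The new observation is that the factorizations in (6) turn (5) into sharp inequalities between any two fractional packings (Lemma 2). This is what makes the relaxation exact.

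### 1.4 Contributions

Section 2 shows that $(\mathcal P_0)$ recovers every measure separated by more than the Rayleigh distance, with an error linear in the noise (Theorem 1 and Proposition 3). For $d=1$ and $|k|\le f_c$ one takes $f=f_c+1$, and the threshold $1/(f_c+1)$ is optimal among all methods.

Our main result is Theorem 2. Above the Rayleigh distance, $(\mathcal P_\lambda)$ returns exactly $N$ spikes and solves the nonconvex problem of minimizing (7). The admissible noise depends on $m_0$ only through its smallest amplitude. Theorem 3 gives the same conclusion with a local measure of the noise.

Section 4 treats thin grids. Theorem 4 gives exact support recovery in the setting of [10]. Corollary 1 lowers the constant of [2] from $1.53$ to $1.22$.

Section 5 shows that, for $d\ge2$, a sequence of packing relaxations succeeds strictly below the Rayleigh distance (Theorem 5). We do not determine the exact limit in these dimensions.

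### 1.5 Notations and preliminaries

We write $\hat m(k)=\int e^{-2\pi ik\cdot x}dm(x)$ and $(\Phi^*w)(x)=\langle w,\varphi(x)\rangle$, the inner product being linear in its first argument. Constants $c_d,C_d>0$ depend only on $d$ and may change from line to line. We fix $L\ge1$ with $\Delta^l\|\nabla^l\varphi(x)\|\le L$ for all $x$ and $l\le2$, and set
$$\|w\|_*=\max_{0\le l\le2}\Delta^l\|\nabla^l\Phi^*w\|_\infty\le L\|w\|.$$
For the ideal filter with $\Delta f\le2\gamma_d$, one can take $L=C_d$.

Given a $\Delta$-separated $m_0$, let $B_\nu=B(x_\nu,r)$. These balls are disjoint, and $F$ denotes the complement of their union. The deviation of a feasible pair from $m_0$ is
$$D(p,m_0)=\sum_\nu\int_{B_\nu}\Big(|b-a_\nu|^2+|a_\nu|^2\frac{|x-x_\nu|^2}{\Delta^2}\Big)d\omega+\sum_\nu|a_\nu|^2\big(1-\omega(B_\nu)\big)+\int_F|b|^2d\omega.\tag{8}$$
All terms are nonnegative, and $D=0$ implies $m=m_0$. For $m=\sum_\nu a'_\nu\delta_{x'_\nu}$ with $x_\nu'\in B_\nu$, it reduces to
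$$\operatorname{dist}(m,m_0)^2=\sum_\nu\Big(|a'_\nu-a_\nu|^2+|a_\nu|^2\frac{|x'_\nu-x_\nu|^2}{\Delta^2}\Big).$$

## 2 Abstract analysis of the packing relaxation

This section studies $(\mathcal P_\lambda)$ without reference to a grid. Convexity comes from the Fourier coefficients of $\psi$, and exactness from its factorization.

### 2.1 Convexity

**Lemma 1.** *The function $\theta$ is $C^1$, positive and strictly radially decreasing in $B$, and $\int\theta=|B|$. With $f_0=\gamma_d/\Delta$,*
$$\hat\psi(k)=\frac1{2|B|}\Big(1+\varepsilon-\frac{|k|^2}{f_0^2}\Big)\hat\theta(k)^2\le\Delta^d.\tag{9}$$

*Proof.* We have $\operatorname{div}\nabla\Omega=-j^2\Omega$. The radial derivative of $\Omega$ at radius $t$ is a negative multiple of $t^{1-d/2}J_{d/2}(jt)$. It is negative on $(0,1)$ and zero at $1$. By the divergence theorem, $\Omega$ has mean zero on the unit ball, so $\Omega_1<0$. The claims on $\theta$ follow.

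Since $\theta$ and $\nabla\theta$ vanish on $\partial B$, the identity $\theta+(r/j)^2\operatorname{div}\nabla\theta=1_B$ holds in the sense of distributions. Hence $\widehat{1_B}(k)=(1-|k|^2/f_0^2)\hat\theta(k)$, which gives the formula. Finally, $\hat\theta$ is real and $|\hat\theta|\le|B|\le\Delta^d$. ∎

If (2) holds and $\Delta f\ge(1+\varepsilon)\gamma_d$, then $\hat\psi(k)\le0$ for $|k|\ge f$, and therefore
$$\|\Phi m\|^2\ge\sum_k\hat\psi(k)_+|\hat m(k)|^2.\tag{10}$$
In the rest of this section we only assume (10). It implies
$$A(m):=\|\Phi m\|^2-\Psi(m)\ge\sum_k\hat\psi(k)_-|\hat m(k)|^2\ge0,\tag{11}$$
where $t_\pm=\max(\pm t,0)$.

**Proposition 1.** *For $\lambda\ge0$, Problem $(\mathcal P_\lambda)$ is convex and has a solution.*

*Proof.* Expanding the square gives
$$\mathcal J_\lambda(p)=A(m)+\psi(0)\int|b|^2d\omega-2\operatorname{Re}\langle y,\Phi m\rangle+\lambda\omega(\mathbb T^d)+\|y\|^2.\tag{12}$$
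The form $A$ is nonnegative, hence convex. Its kernel is continuous, so it is weak* continuous on bounded sets. Moreover,
$$\int|b|^2d\omega=\sup_{g\in C(\mathbb T^d)}\Big(2\operatorname{Re}\int\bar g\,dm-\int|g|^2d\omega\Big),$$
and the supremum is infinite if $m$ has no density in $L^2(\omega)$. This term is thus convex and weak* lower semicontinuous in $(m,\omega)$.

Fractional packings form a convex weak* compact set, with $\omega(\mathbb T^d)\le1/|B|$. Since $|m|(\mathbb T^d)^2\le|B|^{-1}\int|b|^2d\omega$, the sublevel sets of $\mathcal J_\lambda$ are bounded, hence weak* compact. ∎

### 2.2 Packing inequalities

For $\kappa\in\{\chi,\vartheta,\psi\}$ and two feasible pairs, let
$$E_\kappa(p,p')=\kappa(0)\Big(\int|b|^2d\omega+\int|b'|^2d\omega'\Big)-2\operatorname{Re}\iint\kappa(x-x')\,dm(x)\,d\bar m'(x').$$

**Lemma 2.** *$E_\chi$ and $E_\vartheta$ are nonnegative. In particular, $R(p)=\frac12E_\psi(p,p)\ge0$.*

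*Proof.* We have $\chi\ge0$ and $\chi(0)=1$. By (5),
$$\chi*\omega(x)=\frac1{|B|}\int\theta(x-z)\,\omega(B(z,r))\,dz\le1.\tag{13}$$
Hence all three terms are nonnegative in the identity
$$E_\chi=\iint\chi(x-x')|b(x)-b'(x')|^2d\omega\,d\omega'+\int|b|^2(1-\chi*\omega')\,d\omega+\int|b'|^2(1-\chi*\omega)\,d\omega'.\tag{14}$$

Next, fix $z$. Let $\omega_z,\omega'_z$ be the restrictions of $\omega,\omega'$ to $B(z,r)$, with masses $s,s'\le1$. Put $u(x)=b(x)\theta(z-x)$ and $u'(x')=b'(x')\theta(z-x')$. Since $|B|\vartheta(x-x')=\int\theta(z-x)\theta(z-x')dz$, we have $|B|E_\vartheta=\int e(z)\,dz$, where
$$e(z)=\iint|u(x)-u'(x')|^2d\omega_z\,d\omega'_z+(1-s')\int|u|^2d\omega_z+(1-s)\int|u'|^2d\omega'_z.\tag{15}$$
This is nonnegative as well. ∎

When one of the pairs is a separated measure, (15) controls the whole deviation.

**Proposition 2.** *If $m_0$ is $\Delta$-separated, then $E_\vartheta(p,m_0)\ge c_dD(p,m_0)$ for every feasible $p$.*

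*Proof.* We first show that, for $|t|\le3r/2$ and $a,b\in\mathbb C$,
$$\frac1{|B|}\int_{B\cap(B+t)}|b\,\theta(z-t)-a\,\theta(z)|^2dz\ge c_d\Big(|b-a|^2+|a|^2\frac{|t|^2}{\Delta^2}\Big).\tag{16}$$
By scaling, we may work in $\mathbb R^d$ with $r=1$. The function inside the modulus is $(b-a)\theta(z-t)+a|t|q_t(z)$, where $q_t=(\theta(\cdot-t)-\theta)/|t|$. In polar coordinates $t=se$, the function $q_t$ extends continuously to $s=0$ by $-\partial_e\theta$.

At $z=t/2$ we have $q_t(z)=0$ and $\theta(z-t)>0$. Also, $q_t$ is not identically zero on $B\cap(B+t)$. So $\theta(\cdot-t)$ and $q_t$ are linearly independent there. Their Gram matrix is continuous and positive definite on the compact set of $(s,e)$, which proves (16).

Now use (15) with $p'=m_0$. For $z\in B_\nu$ we have $\omega_z'=\delta_{x_\nu}$, so
$$e(z)=\int_{B(z,r)}|b(x)\theta(z-x)-a_\nu\theta(z-x_\nu)|^2d\omega(x)+\big(1-\omega(B(z,r))\big)|a_\nu|^2\theta(z-x_\nu)^2.$$
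Let $B_\nu^*=B(x_\nu,3r/2)$. We apply (16) to the first term. In the second we keep only the points with $|z-x_\nu|<r/2$, for which $B(z,r)\subset B_\nu^*$. This gives
$$\frac1{|B|}\int_{B_\nu}e\ge c_d\int_{B_\nu^*}\Big(|b-a_\nu|^2+|a_\nu|^2\frac{|x-x_\nu|^2}{\Delta^2}\Big)d\omega+c_d|a_\nu|^2\big(1-\omega(B_\nu^*)\big)_+.$$
On $B_\nu^*\setminus B_\nu$, the integrand is at least $(|a_\nu|^2+|b|^2)/12$. Moreover,
$$1-\omega(B_\nu)\le(1-\omega(B_\nu^*))_++\omega(B_\nu^*\setminus B_\nu).$$
Summing over $\nu$ therefore controls all of (8), except the integral of $|b|^2$ outside $\bigcup_\nu B_\nu^*$.

For $x$ outside this union, $B(x,r/2)\subset F$. For $z\in F$ we have $e(z)=\int|b(x)|^2\theta(z-x)^2d\omega(x)$. So $|B|^{-1}\int_Fe$ controls the remaining part. ∎

### 2.3 Exact and stable recovery

Let $m_0$ be $\Delta$-separated and let $p$ be feasible. Since $\Psi(m_0)=\psi(0)\sum_\nu|a_\nu|^2$, we have $R(p)=E_\psi(p,m_0)-\Psi(m-m_0)$. Consequently,
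$$S(p,m_0):=\|\Phi(m-m_0)\|^2+R(p)=A(m-m_0)+E_\psi(p,m_0)\ge\mu D(p,m_0).\tag{17}$$
Here and below, $\mu=c_d\varepsilon$ is the constant given by Proposition 2, chosen so that $\mu\le\varepsilon$. With $w=y-\Phi m_0$, we also have
$$\mathcal J_\lambda(p)-\mathcal J_\lambda(m_0)=S(p,m_0)-2\operatorname{Re}\langle w,\Phi(m-m_0)\rangle+\lambda\big(\omega(\mathbb T^d)-N\big).\tag{18}$$

**Theorem 1.** *Let $m_0$ be $\Delta$-separated and let $\tau\ge0$. Every feasible $p$ with $\mathcal J_0(p)\le\mathcal J_0(m_0)+\tau^2$ satisfies*
$$\mu D(p,m_0)\le S(p,m_0)\le(2\|w\|+\tau)^2.$$
*In particular, if $\varepsilon>0$ and $w=0$, every solution of $(\mathcal P_0)$ has $m=m_0$.*

*Proof.* Since $R\ge0$, we have $\|\Phi(m-m_0)\|\le\sqrt S$. Then (18) gives $S\le2\|w\|\sqrt S+\tau^2$, so $\sqrt S\le2\|w\|+\tau$. ∎

Without noise, no margin is needed. One may take $\varepsilon=\lambda=0$ and $\Delta=\gamma_d/f$, which leaves no parameter to tune.

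**Proposition 3.** *Let $\varepsilon=0$ and $w=0$. Assume that the separation of $m_0$ is at least $\Delta$ if $d\ge2$, and greater than $\Delta$ if $d=1$. Then every solution of $(\mathcal P_0)$ has $m=m_0$.*

*Proof.* Theorem 1 gives $S=0$, so the three terms of (14) vanish for $p'=m_0$. Consider the second one. By (13), for $\omega$-almost every $x$ with $b(x)\ne0$, the balls $B_\nu$ cover $B(x,r)$ up to a null set. Their closures then cover it entirely.

These closures are disjoint if $d=1$. If $d\ge2$ they meet in finitely many points, whose removal does not disconnect $B(x,r)$. In both cases $B(x,r)$ lies in a single closure, so $x$ is one of the $x_\nu$.

By the first term of (14), $b=a_\nu\neq0$ holds $\omega$-almost everywhere on $B(x_\nu,\Delta)$. On this ball, $\omega$ is therefore carried by $x_\nu$. The third term gives $\omega(\{x_\nu\})=1$. ∎

### 2.4 Optimality conditions

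The next result certifies that a separated candidate solves the relaxation. It only involves the residual of the candidate.

**Proposition 4.** *Let $\varepsilon>0$. Let $m_1=\sum_\nu a_\nu\delta_{x_\nu}$ be $\Delta$-separated, with $|a_\nu|\ge\alpha_1$ and support in a closed set $Z$. Put $g=\Phi^*(y-\Phi m_1)$, and let $G\ge\|y-\Phi m_1\|_*$. Assume that*
$$2G^2/\mu<\lambda\le\mu\alpha_1^2/8,\tag{19}$$
*and that, for every $\nu$,*
$$g(x_\nu)=0,\qquad|\operatorname{Re}(\bar a_\nu g(x))|\le\frac\mu8|a_\nu|^2\frac{|x-x_\nu|^2}{\Delta^2}\quad\text{for }x\in Z\cap B_\nu.\tag{20}$$
*Then $m_1$ is the unique minimizer of $\mathcal J_\lambda$ among feasible pairs supported in $Z$.*

*Given (19), condition (20) holds with $Z=\mathbb T^d$ whenever*
$$g(x_\nu)=0\quad\text{and}\quad\operatorname{Re}(\bar a_\nu\nabla g(x_\nu))=0\quad\text{for all }\nu.\tag{21}$$

*Proof.* From (19), $G\le\mu\alpha_1/4$. The last claim then follows from Taylor's formula.

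For $x\in Z\cap B_\nu$, put $s=|x-x_\nu|/\Delta$. Then $|g(x)|\le Gs$, and
$$2|\operatorname{Re}(\bar bg(x))|\le2Gs|b-a_\nu|+\frac\mu4|a_\nu|^2s^2\le\frac\mu2\big(|b-a_\nu|^2+|a_\nu|^2s^2\big).$$
On $F$ we use $2|bg|\le\frac\mu2|b|^2+2G^2/\mu$. Finally,
$$\lambda(\omega(\mathbb T^d)-N)\ge\lambda\omega(F)-\frac\mu8\sum_\nu|a_\nu|^2(1-\omega(B_\nu)).$$
Apply (17) and (18) at $m_1$. The inner product in (18) equals $\int g\bar b\,d\omega$, because $g$ vanishes on the support of $m_1$. We obtain
$$\mathcal J_\lambda(p)-\mathcal J_\lambda(m_1)\ge\frac\mu2D(p,m_1)+\Big(\lambda-\frac{2G^2}\mu\Big)\omega(F).$$
The right-hand side vanishes only if $\omega=\sum_\nu\delta_{x_\nu}$ and $m=m_1$. ∎

## 3 Support recovery above the Rayleigh distance

In this section and the next, we assume (2) and
$$0<\varepsilon\le1,\qquad\Delta f\ge(1+\varepsilon)\gamma_d,\qquad m_0\text{ is }(1+\varepsilon)\Delta\text{-separated},\qquad|a_\nu|\ge\alpha>0.\tag{22}$$
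For $f>2\gamma_d$, any separation greater than $\gamma_d/f$ is covered by a suitable choice of $\varepsilon$ and $\Delta$.

### 3.1 Noise in the Hilbert norm

**Theorem 2.** *Assume (2), (22) and*
$$\frac{2L^2}{\mu}\|w\|^2<\lambda\le\frac{\varepsilon\mu}{32}\alpha^2.$$
*Then $(\mathcal P_\lambda)$ has a unique solution. It is a $\Delta$-separated measure $m_1$ with exactly $N$ spikes, one in each $B_\nu$, and*
$$\operatorname{dist}(m_1,m_0)\le2\|w\|/\sqrt\mu.$$
*Moreover, $m_1$ is the unique minimizer of $\|y-\Phi m\|$ among $\Delta$-separated measures with at most $N$ spikes.*

*Proof.* Let $m_1=\sum_\nu a'_\nu\delta_{x'_\nu}$ minimize $\|y-\Phi m\|$ over the compact set
$$|a'_\nu-a_\nu|\le\alpha/2,\qquad|x'_\nu-x_\nu|\le\varepsilon\Delta/4.$$
All these measures are $\Delta$-separated, and $\|y-\Phi m_1\|\le\|w\|$. Theorem 1 thus gives the bound on $\operatorname{dist}(m_1,m_0)$.

The hypothesis implies $\|w\|^2<\varepsilon\mu^2\alpha^2/64\le\varepsilon^2\mu\alpha^2/64$. Hence $\operatorname{dist}(m_1,m_0)<\varepsilon\alpha/4$, and $m_1$ is interior to the compact set. Its first-order optimality conditions are (21). Proposition 4 applies with $\alpha_1=\alpha/2$ and $G=L\|w\|$. The last claim follows from (7). ∎

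**Remark 1 (Comparison with the Beurling Lasso).** In the stated range, $m_1$ does not depend on $\lambda$, so the amplitudes are not shrunk. If $\Phi$ is a convolution whose symbol never vanishes, such as a Gaussian blur, the theorem applies at arbitrarily small separations, at the price of a large $L$. In contrast, (4) cannot recover two close spikes of opposite signs [9, 31].

### 3.2 Noise in a local norm

On a large field of view, $\|w\|$ may be large although the noise is weak near each point. The norm $\|w\|_*$ is then the relevant one. Assume that the kernel $K(x,x')=\langle\varphi(x'),\varphi(x)\rangle$ satisfies
$$\Delta^{l+l'}|\nabla_x^l\nabla_{x'}^{l'}K(x,x')|\le L^2(1+|x-x'|/\Delta)^{-d-1},\qquad0\le l,l'\le2.\tag{23}$$
For the ideal filter, this is obtained by multiplying the data by a smooth cutoff equal to one on a slightly smaller ball of frequencies.

**Theorem 3.** *Assume (2), (22) and (23). There are $C,c>0$, depending only on $d,\varepsilon,L$, such that the following holds for $C\|w\|_*^2<\lambda\le c\alpha^2$. The unique solution of $(\mathcal P_\lambda)$ is a $\Delta$-separated measure $\sum_{\nu=1}^Na'_\nu\delta_{x'_\nu}$, and*
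$$\max_\nu\Big(|a'_\nu-a_\nu|+|a_\nu|\frac{|x'_\nu-x_\nu|}\Delta\Big)\le C\|w\|_*.$$

*Proof.* All implicit constants depend only on $d,\varepsilon,L$. For $\xi=(u_\nu,t_\nu)_\nu\in(\mathbb C\times\mathbb R^d)^N$, let $m(\xi)$ have amplitudes $a'_\nu=a_\nu+u_\nu$ and positions $x'_\nu=x_\nu+\Delta t_\nu/|a_\nu|$. Let $\Gamma$ be the real differential of $\xi\mapsto\Phi m(\xi)$ at $0$, and let $M=\Gamma^{\mathsf T}\Gamma$.

For small $s$, the measure $m(s\xi)$ is $\Delta$-separated. Applying (17) to it and letting $s\to0$ gives $M\succeq\mu I$. By (23) and Lemma 3 in the Appendix, $M^{-1}$ has norm $O(1)$ on $\ell^\infty$.

Let $\|w\|_*\le\rho\le\varepsilon\alpha/4$ and $|\xi|_\infty\le\rho$. The right-hand side of (23) has bounded sums over separated sets. Taylor's formula therefore gives
$$\|\Gamma\xi\|_*=O(\rho),\qquad\|\Phi m(\xi)-\Phi m_0-\Gamma\xi\|_*=O(\rho^2/\alpha).$$
So the residual $w_\xi=y-\Phi m(\xi)$ has $\|w_\xi\|_*=O(\rho)$. With $g=\Phi^*w_\xi$, define
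$$H(\xi)_\nu=\Big(g(x'_\nu),\ \frac{\Delta}{|a_\nu|}\operatorname{Re}\big(\bar a'_\nu\nabla g(x'_\nu)\big)\Big).$$
Replacing $(a'_\nu,x'_\nu)$ by $(a_\nu,x_\nu)$ in this expression yields $(\Gamma^{\mathsf T}w_\xi)_\nu$, with an error $O(\rho^2/\alpha)$. Thus, in $\ell^\infty$,
$$H(\xi)=\Gamma^{\mathsf T}w-M\xi+O(\rho^2/\alpha),\qquad \xi+M^{-1}H(\xi)=O(\|w\|_*+\rho^2/\alpha).$$

Take $\rho=C_1\|w\|_*$ with $C_1$ large. If $\|w\|_*/\alpha$ is small enough, the map $\xi\mapsto\xi+M^{-1}H(\xi)$ sends the ball $|\xi|_\infty\le\rho$ into itself. Brouwer's theorem gives a zero of $H$, that is, a $\Delta$-separated measure satisfying (21). For $C$ large and $c$ small, Proposition 4 applies with $\alpha_1=\alpha/2$ and $G=O(\|w\|_*)$. ∎

For a low-pass filter with cutoff $O(1/\Delta)$ and white noise of level $\sigma$, $\|w\|_*$ is at most of order $\sigma\sqrt{\log(1/\Delta)}$ with high probability. The required signal-to-noise ratio is then independent of $N$.

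## 4 The packing relaxation on thin grids

Let $\mathcal G=(h\mathbb Z/\mathbb Z)^d$, where $1/h$ is an integer and $2h\sqrt d\le\varepsilon\Delta$. Problem $(\mathcal P_\lambda^h)$ minimizes $\mathcal J_\lambda$ over the pairs supported in $\mathcal G$ such that
$$\omega\big(B(z,r+h\sqrt d/2)\big)\le1\quad\text{for all }z\in\mathcal G.$$
These constraints imply (5). In (12), we may replace $\int|b|^2d\omega$ by $\sum_zt_z$, with $t_z\ge0$ and $|m_z|^2\le t_z\omega_z$. So $(\mathcal P_\lambda^h)$ is a second-order cone program with $O(h^{-d})$ variables and constraints.

### 4.1 Spikes on the grid

**Theorem 4.** *Assume (2), (22) and $\operatorname{supp}m_0\subset\mathcal G$. Suppose that*
$$\frac{2L^2}\mu\|w\|^2<\lambda\le\frac{\mu\alpha^2}{32}\qquad\text{and}\qquad L\|w\|\le\frac{\mu\alpha h}{16\Delta}.$$
*Then $(\mathcal P^h_\lambda)$ has a unique solution. Its support is that of $m_0$, and its amplitudes are the least-squares amplitudes on this support.*

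*Proof.* Let $m_1=\sum_\nu a'_\nu\delta_{x_\nu}$ be a least-squares fit on $\operatorname{supp}m_0$. Theorem 1 gives $|a'_\nu-a_\nu|\le2\|w\|/\sqrt\mu\le\alpha/4$. The measure $m_1$ is feasible for $(\mathcal P_\lambda^h)$.

The normal equations say that $g=\Phi^*(y-\Phi m_1)$ vanishes at each $x_\nu$. Let $G=L\|w\|$. For a grid point $x\ne x_\nu$ in $B_\nu$, the number $s=|x-x_\nu|/\Delta$ is at least $h/\Delta$. Hence
$$|a'_\nu g(x)|\le|a'_\nu|Gs\le|a'_\nu|\frac{G\Delta}hs^2\le\frac\mu8|a'_\nu|^2s^2.$$
Proposition 4 applies with $Z=\mathcal G$ and $\alpha_1=\alpha/2$. ∎

**Remark 2 (Comparison with the Lasso and C-BP).** In the same setting, [10] finds $2N$ spikes for arbitrarily small noise. Here there are $N$ spikes, and the upper bound on $\lambda$ does not depend on $h$. The noise level $O(\alpha h/\Delta)$ has the best possible order, because moving a spike of amplitude $\alpha$ by one grid step changes the data by at most $L\alpha h/\Delta$.

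### 4.2 Spikes off the grid

For arbitrary positions, $N$ spikes can be read from an approximate solution.

**Proposition 5.** *Assume (2) and (22). Let $m_h=\sum_\nu a_\nu\delta_{x_\nu^h}$, where $x_\nu^h$ is a grid point nearest to $x_\nu$. Then $m_h$ is feasible for $(\mathcal P^h_0)$. Let $p$ be feasible for this problem, with $\mathcal J_0(p)\le\mathcal J_0(m_h)+\tau^2$, and suppose that*
$$\delta:=\frac1{\sqrt\mu}\Big(2\|w\|+\tau+\frac{Lh\sqrt d}\Delta\sum_\nu|a_\nu|\Big)\le\frac\alpha{20}.$$
*From $p$ and $\alpha$, one computes in polynomial time a measure $\tilde m$ with exactly $N$ spikes and $\operatorname{dist}(\tilde m,m_0)\le2\delta$.*

*Proof.* The separation of $m_h$ is at least $\Delta+h\sqrt d$, so it is feasible. Theorem 1, applied to $m_h$, gives $D(p,m_h)\le\delta^2$.

Center the balls $B_\nu$ at $x_\nu^h$. Let $W=\{|b|\ge\alpha/2\}$ and $U_\nu=B(x_\nu^h,\Delta/10)$. The integrands in (8) are at least $\alpha^2/100$ on $W\setminus\bigcup_\nu U_\nu$ and on each $B_\nu\setminus(W\cap U_\nu)$. Therefore
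$$\omega\Big(W\setminus\bigcup_\nu U_\nu\Big)\le\frac14,\qquad\omega(W\cap U_\nu)\ge\frac34.$$

Call $z\in\mathcal G$ *heavy* if $\omega(W\cap B(z,\Delta/10))>1/2$. Each $x_\nu^h$ is heavy, and each heavy point is within $\Delta/5$ of some $x_\nu^h$. A maximal $r$-separated set of heavy points thus contains exactly one point $z_\nu$ for each $\nu$. The ball $V_\nu=B(z_\nu,3\Delta/10)$ satisfies $U_\nu\subset V_\nu\subset B_\nu$.

Define the amplitude and the position of the $\nu$-th spike of $\tilde m$ as the $\omega$-averages of $b$ and $x$ over $V_\nu$. Jensen's inequality gives $\operatorname{dist}(\tilde m,m_h)^2\le\frac43\delta^2$. Since $\operatorname{dist}(m_h,m_0)\le\delta/2$, the claim follows. ∎

### 4.3 Mixtures of Airy disks

In the model of [2], one observes $n$ independent photons $X_1,\dots,X_n\in\mathbb R^2$ with density $\sum_\nu a_\nu I(x-x_\nu)$, where
$$I(x)=\frac{J_1(|x|/\sigma)^2}{\pi|x|^2},\qquad a_\nu\ge\alpha,\qquad\sum_\nu a_\nu=1.$$
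The Fourier transform $\hat I$ is continuous, positive for $|\xi|<1/(\pi\sigma)$, and zero elsewhere. The Abbe limit is $\pi\sigma$, and the Rayleigh distance is $\gamma_2\pi\sigma$.

**Corollary 1.** *Fix $\varepsilon\in(0,1]$. Suppose that $|x_\nu|\le\varrho$ and that the sources are $(1+\varepsilon)^3\gamma_2\pi\sigma$-separated. Given $\sigma,\varrho,\alpha$ and $n\ge C_\varepsilon\alpha^{-2}$ photons, an algorithm running in time polynomial in $n$ and $\varrho/\sigma$ returns, with probability at least $9/10$, exactly $N$ sources with*
$$\sum_\nu\Big(|\tilde a_\nu-a_\nu|^2+a_\nu^2\frac{|\tilde x_\nu-x_\nu|^2}{\sigma^2}\Big)\le\frac{C_\varepsilon}n.$$

*Proof.* Set $\Delta=(1+\varepsilon)^2\gamma_2\pi\sigma$ and $f=1/((1+\varepsilon)\pi\sigma)$. Choose the unit of length so that $\varrho+\Delta=1/2$. Then (22) holds on $\mathbb T^2$. Take $(\Phi m)_k=\Delta\hat m(k)$ for $|k|<f$, and
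$$y_k=\frac{\Delta}{n\hat I(k)}\sum_{l=1}^ne^{-2\pi ik\cdot X_l}.$$
This is an unbiased estimate of $\Phi m_0$. There are $O(\Delta^{-2})$ frequencies, and on them $\hat I$ is bounded below in terms of $\varepsilon$. Hence $\mathbb E\|w\|^2=O_\varepsilon(1/n)$.

Take $\tau=n^{-1/2}$ and $h$ of order $\varepsilon\Delta n^{-1/2}$. The grid has $O_\varepsilon(n(1+\varrho/\sigma)^2)$ points. Add the constraints $t_z\le1$, which $m_h$ satisfies. The resulting bounded convex program is solved to accuracy $\tau^2$ in polynomial time by the ellipsoid method [17]. Markov's inequality and Proposition 5 conclude the proof. ∎

**Remark 3 (Comparison with subspace methods).** The analysis of [2] rests on the conditioning of a Vandermonde matrix with frequencies $|k|<f/2$. That route cannot reach the Rayleigh distance. On a square lattice of step $\Delta$, the measure with checkerboard signs has no frequency below $1/(\sqrt2\Delta)$. The matrix is then singular for $\Delta f\le\sqrt2$.

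## 5 The diffraction limit

Let $\gamma_d^\star$ be the infimum of the numbers $\gamma$ for which there is a constant $C$ such that
$$D(m,m_0)\le C\Delta^d\sum_{|k|<f}|\hat m(k)-\hat m_0(k)|^2\tag{24}$$
whenever $\Delta\le1/2$, $\Delta f\ge\gamma$, and $m,m_0$ are $\Delta$-separated. This is the threshold for uniformly Lipschitz recovery by any method. Inequality (17) gives $\gamma_d^\star\le\gamma_d$.

### 5.1 Lattice obstructions

We recall the standard lower bound; see [2] for the hexagonal case. Let $\ell(\Lambda)$ be the minimal distance of a lattice $\Lambda\supset\mathbb Z^d$. The Dirac comb on $\Lambda/\mathbb Z^d$ and its translates are $\ell(\Lambda)$-separated. They have the same Fourier coefficients for $|k|<\ell(\Lambda^*)$, where $\Lambda^*$ is the dual lattice. Up to scaling, such lattices are dense among all lattices, so
$$\gamma_d^\star\ge\sup_\Lambda\ell(\Lambda)\ell(\Lambda^*).$$

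For $d=1$ this gives $\gamma_1^\star=1$, and the comb with $f_c+1$ points shows that Proposition 3 is sharp for every $f_c\geq1$. For $d=2$ it gives $\gamma_2^\star\ge2/\sqrt3$, so the Rayleigh distance is within $6\%$ of the limit. As $d\to\infty$, there are self-dual lattices with $\ell(\Lambda)^2\ge(1+o(1))d/(2\pi e)$ by the Conway–Thompson theorem [26], while $\gamma_d\sim d/(2\pi)$. The loss is thus at most a factor $e+o(1)$.

### 5.2 Below the Rayleigh distance

Intervals tile the line, but for $d\ge2$ a packing of equal balls leaves holes. These holes make it possible to recover a thin band of missing frequencies.

Take $\varepsilon=0$, $f_0=\gamma_d/\Delta$ and $f=(1-\eta)f_0$. We observe $y_k=\hat m_0(k)+w_k$ for $|k|<f$, and write $\|w\|^2=\Delta^d\sum_{|k|<f}|w_k|^2$. Starting from $m^0=0$, let $p^{n+1}=(m^{n+1},\omega^{n+1})$ minimize
$$\Delta^d\sum_{|k|<f}|\hat m(k)-y_k|^2+\sum_{f\le|k|<f_0}\hat\psi(k)|\hat m(k)-\hat m^n(k)|^2+R(p).\tag{25}$$
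By Lemma 1, this is an instance of $(\mathcal P_0)$ for which (10) holds, so it is convex. We measure errors by
$$\|m\|_\theta^2=|B|^{-1}\|\theta*m\|_{L^2}^2.$$
For two $\Delta$-separated measures, $\|m-m_0\|_\theta^2=E_\vartheta(m,m_0)\ge c_dD(m,m_0)$.

**Theorem 5.** *For each $d\ge2$ there is $\eta=\eta_d>0$ such that, for all $\Delta\le1/2$ and every $\Delta$-separated $m_0$,*
$$\|m^n-m_0\|_\theta^2\le2^{-n}\|m_0\|_\theta^2+C_d\|w\|^2.$$

**Corollary 2.** *For $d\ge2$, $\gamma_d^\star<\gamma_d$. In the plane, $2/\sqrt3\le\gamma_2^\star<\gamma_2$.*

The proof uses the Logvinenko–Sereda theorem in the uniform form of [24]. Let $Y\subset\mathbb R^d$ meet every ball of radius $2$ in measure at least $c>0$. If $u\in L^2(\mathbb R^d)$ has spectrum in a ball of radius $\rho$, then $\|u\|_{L^2}\le C(d,c,\rho)\|u\|_{L^2(Y)}$.

*Proof of Theorem 5.* A packing of unit balls leaves uncovered a volume at least $c_d$ in every ball of radius $2$. Indeed, only boundedly many unit balls meet it. If the claim failed, compactness would give a packing whose closed balls cover it. The connectedness argument of Proposition 3 rules this out.

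Let $v$ be a trigonometric polynomial with frequencies $|k|<2f_0$. Multiply it by $\prod_l\sin(\pi x_l)/(\pi x_l)$, whose squared integer translates sum to one. After rescaling lengths by $1/r$, the product has spectrum in a ball of radius $C_d$. The Logvinenko–Sereda theorem, applied to the periodic lift of $F$, gives
$$\|v\|_{L^2(\mathbb T^d)}\le C_d\|v\|_{L^2(F)}.\tag{26}$$

Now let $p$ be feasible and put $v=\theta*(m-m_0)$. On $F$ we have $v=\theta*m$. Since $\theta*\omega\le\theta(0)$ by (5), the Cauchy–Schwarz inequality gives $|v|^2\le\theta(0)\,\theta*(|b|^2\omega)$ there. With $\omega_0=\sum_\nu\delta_{x_\nu}$, (13) and (14) yield
$$\frac1{|B|}\int_F|v|^2\le\theta(0)\int|b|^2(1-\chi*\omega_0)\,d\omega\le2\theta(0)E_\psi(p,m_0).$$
Let $v_{\rm hi}$ be the part of $v$ with frequencies $|k|\ge2f_0$. By (9) and (11), $|B|^{-1}\|v_{\rm hi}\|_{L^2}^2\le A(m-m_0)$. Applying (26) to $v-v_{\rm hi}$, we obtain
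$$\|m-m_0\|_\theta^2\le C_0\,S(p,m_0),\tag{27}$$
where $C_0\ge1$ depends only on $d$, and in particular not on $\eta$.

For $f\le|k|<f_0$, (9) gives $\hat\psi(k)\le\eta|B|^{-1}\hat\theta(k)^2$. The squared norm of the noise in the instance (25) is therefore at most $\|w\|^2+\eta\|m^n-m_0\|_\theta^2$. Theorem 1 and (27) give
$$\|m^{n+1}-m_0\|_\theta^2\le4C_0\big(\|w\|^2+\eta\|m^n-m_0\|_\theta^2\big).$$
Choosing $\eta=1/(8C_0)$ proves the theorem. ∎

*Proof of Corollary 2.* Run the iteration on the exact data of a second $\Delta$-separated measure $m$. By Theorem 5, $\|m^n-m\|_\theta\to0$. The same data are noisy observations of $m_0$, with $w_k=\hat m(k)-\hat m_0(k)$. Applying Theorem 5 to $m_0$ and letting $n\to\infty$ gives (24) for $\Delta f=(1-\eta_d)\gamma_d$, hence for all larger $f$. ∎

## Conclusion

Above the Rayleigh distance, least-squares fitting of separated spikes has a convex extension, and this extension is exact up to a noise level proportional to the weakest spike. It returns the right number of spikes, both without a grid and on thin grids that contain them. The separation it requires is optimal on the circle and within $6\%$ of optimal in the plane.

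The method uses separation as a constraint, so it says nothing about clusters of closer spikes. The constants $c_d$ and $\eta_d$ come from compactness arguments and have not been evaluated, and we have run no numerical experiments. The main open question is whether the hexagonal lattice gives the exact planar limit, that is, whether $\gamma_2^\star=2/\sqrt3$.

## Appendix. Inverse of a Gram matrix with off-diagonal decay

The following estimate is a form of Wiener's lemma, in the spirit of Jaffard [22]. We include a proof, based on Sjöstrand's localization argument [30], to make clear that the constant is uniform.

**Lemma 3.** *Let $M\succeq\mu I$, with $\mu>0$, be a symmetric block matrix indexed by a $\Delta$-separated subset of $\mathbb T^d$. Suppose that $|M_{\nu\nu'}|\le C_1(1+|x_\nu-x_{\nu'}|/\Delta)^{-d-1}$. Then $|\xi|_\infty\le C|M\xi|_\infty$ for all $\xi$, where $C$ depends only on $d,\mu,C_1$.*

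*Proof.* Measure lengths in units of $\Delta$. For $T\ge2$, let $Q$ be the largest $\ell^2$ norm of the restriction of $\xi$ to a ball of radius $T$. Let $P_z$ be multiplication by $\min(1,(2-|x_\nu-z|/T)_+)$. Then
$$\mu|P_z\xi|_2\le|P_zM\xi|_2+|[M,P_z]\xi|_2.$$
The first term on the right is at most $CT^{d/2}|M\xi|_\infty$.

Split $\xi=\xi'+\xi''$, where $\xi'$ is the restriction to $B(z,4T)$. Then $|\xi'|_2\le CQ$. Since the cutoff is $1/T$-Lipschitz and bounded by one, Schur's test gives $\|[M,P_z]\|\le C(\log T)/T$.

For the far part, $[M,P_z]\xi''=-P_zM\xi''$. Each ball of radius $T$ carries $\ell^1$ mass at most $CT^{d/2}Q$. Summing over dyadic annuli gives $|(M\xi'')_\nu|\le CT^{-1-d/2}Q$ for $x_\nu\in B(z,2T)$. Hence $|P_zM\xi''|_2\le CQ/T$.

Taking the supremum over $z$, we get
$$\mu Q\le CT^{d/2}|M\xi|_\infty+C\frac{\log T}TQ.$$
For $T$ large, the last term is absorbed. Since $|\xi|_\infty\le Q$, the lemma follows. ∎
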